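\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fcorr}{f'_{\mathrm{corr}}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nm}{Nm}
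\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Arithmetic transfer at all levels of the Lubin--Tate tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an arithmetic transfer identity for quadratic CM cycles on the Lubin--Tate tower of height $2n$. It holds for every $n$, every Drinfeld level, and arbitrary separable quadratic extensions, including wildly ramified ones. The intersection number attached to a test function equals the derivative of the Guo--Jacquet orbital integral of any transfer, up to the orbital integral of an explicit compactly supported correction.

For a $p$-adic field and a single quadratic extension, it follows that every test function has a transfer whose derivative is exactly the intersection number.

The proof extends to arbitrary level the encoding of parahoric orbital integrals by a symmetric function, due to Kivinen and Tsai. The correction is the analogue of a power sum.
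\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Formulas of Gross--Zagier type compare intersection numbers of special cycles with derivatives of orbital integrals, one place at a time. At a place of good reduction the comparison is an arithmetic fundamental lemma \cite{ZW}. In the presence of level structure or ramification it is called arithmetic transfer \cite{RSZ}, and in higher dimension the cases known to us all have parahoric level. In this paper we prove arithmetic transfer on the whole Lubin--Tate tower.

Let $F$ be a non-archimedean local field with ring of integers $\cO$, uniformizer $\varpi$, valuation $v$ and residue cardinality $q$. Put $G=GL_{2n}(F)$. Fix separable quadratic field extensions $K_1,K_2$ of $F$, possibly equal, and embeddings $\Psi_i:\cO_{K_i}\to\Mat_{2n}(\cO)$. Let $\mathbb X$ be the one-dimensional formal $\cO$-module of height $2n$ over $\overline{\mathbb F}_q$, and let $D=\End(\mathbb X)\otimes F$. Let $\mathcal M_m$ be its deformation space with Drinfeld level $\varpi^m$, which has dimension $2n$.

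A pair $\beta$ of embeddings $K_1,K_2\to D$, together with the pair $(\Psi_1,g\Psi_2g^{-1})$ for $g\in GL_{2n}(\cO)$, defines two cycles of dimension $n$ on $\mathcal M_m$. Write $I_m(\beta,g)$ for their intersection multiplicity. Each of the two pairs has an invariant, a monic polynomial of degree $n$ over $F$ (Section \ref{sec:orb}). We denote these by $P_\beta$ and $P^\Psi_g$, the latter being defined for all $g\in G$. For $f\in C_c^\infty(G)$ and regular semisimple $\beta$, put
\[
\Int(\beta,f)=\int_G f(g)\,|\Res(P_\beta,P^\Psi_g)|^{-1}\,dg .
\]

\begin{theorem}[Li \cite{Li1}, Howard--Li \cite{HL}]\label{thm:li}
Let $U_m\subset GL_{2n}(\cO)$ be the principal congruence subgroup of level $m\geq 0$. There is an explicit constant $c_m>0$, independent of $\beta$ and $g$, such that $I_m(\beta,g)=\Int(\beta,c_m\one_{U_mg})$ for all regular semisimple $\beta$.
\end{theorem}

The analytic side lives on a second copy $G'$ of $GL_{2n}(F)$. A function $f'\in C_c^\infty(G')$ has twisted orbital integrals $O(P,f',s)$, indexed by the same polynomials $P$. It is a \emph{transfer} of $f$ if its orbital integrals at $s=0$ match those of $f$. We write
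\[
O(P,f')=O(P,f',0),\qquad \partial O(P,f')=\frac1{\log q}\,\frac{d}{ds}\Big|_{s=0}O(P,f',s).
\]
If $f'$ is a transfer, then $O(P_\beta,f')=0$. The arithmetic transfer problem asks whether $\partial O(P_\beta,f')$ accounts for $\Int(\beta,f)$. Both quantities are in general unbounded as $\beta$ degenerates, and the problem is to match their singularities.

We recall what is known. For $n=1$ the comparison goes back to Gross \cite{Gr}. Arbitrary level is treated for $n=1$ by Yuan, Zhang and Zhang \cite{YZZ}, and in the language of relative trace formulas by Qiu \cite{Qiu}. For $m=0$ and $K_1$ unramified, the linear arithmetic fundamental lemma of \cite{Li1,HL} predicts an exact identity. Li verified it for $n\le2$ \cite{Li2,Li3}, and Li and Mihatsch reduced its non-basic version to the basic one \cite{LM1}. In \cite{LM2} they formulated arithmetic transfer conjectures at parahoric level for inner forms of $GL_{2n}$ and proved them for the division algebras of invariant $1/4$ and $3/4$; see also \cite{HM}. For unitary groups the conjectures are due to Rapoport, Smithling and Zhang \cite{RSZ}, and maximal parahoric levels are treated in \cite{ZZ}. For $n\geq2$ we know of no earlier result at deeper level, or with both $K_1$ and $K_2$ ramified.

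\subsection{Main results}
We prove three statements.
\begin{enumerate}
\item Arithmetic transfer holds for every test function and every transfer of it (Theorem \ref{thm:main}).
\item For $p$-adic $F$ and $K_1\cong K_2$, every test function has a transfer which needs no correction (Corollary \ref{cor:main}).
\item Both follow from an identity on $G'$ alone, in which the correction is given by a finite formula (Theorem \ref{thm:analytic}).
\end{enumerate}
The first is stated in the two forms that are standard since \cite{RSZ}. There is no restriction on $n$, on the characteristic of $F$, or on the ramification of $K_1$ and $K_2$.

\begin{theorem}\label{thm:main}
Let $f\in C_c^\infty(G)$ and let $f'\in C_c^\infty(G')$ be a transfer of $f$.
\begin{enumerate}
\item[(a)] There is $\fcorr\in C_c^\infty(G')$ such that, for all regular semisimple $\beta$,
\[
\Int(\beta,f)=\partial O(P_\beta,f')+O(P_\beta,\fcorr).
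\]
\item[(b)] There is a transfer $f''$ of $f$ such that $\Int(\beta,f)=\partial O(P_\beta,f'')$ for all regular semisimple $\beta$.
\end{enumerate}
\end{theorem}

Combining this with the existence of transfers, due to C. Zhang \cite{ZC}, we obtain an unconditional statement.

\begin{corollary}\label{cor:main}
Let $F$ have characteristic zero and let $K_1\cong K_2$ be any quadratic field extension. Then every $f\in C_c^\infty(G)$ has a transfer $f''$ with $\Int(\beta,f)=\partial O(P_\beta,f'')$ for all regular semisimple $\beta$. In particular, for every $m\geq 0$ and $g\in GL_{2n}(\cO)$, the function $c_m\one_{U_mg}$ has a transfer $f''$ with
\[
I_m(\beta,g)=\partial O(P_\beta,f'')\quad\text{for all regular semisimple }\beta.
\]
\end{corollary}

For $f'\in C_c^\infty(G')$, let $\sigma'_{f'}$ be the measure on monic polynomials of degree $n$ obtained by pushing forward $f'$ times the transfer factor (Definition \ref{def:transfer}).

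\begin{theorem}\label{thm:analytic}
Fix $f'\in C_c^\infty(G')$ and a nonzero $\lambda\in\cO$, and define $\fcorr\in C_c^\infty(G')$ by \eqref{eq:corr}. Let $P$ be irreducible and regular semisimple, with a root $w$ such that $\lambda w$ is integral. If $\sigma'_{f'}$ vanishes near $P$, then $O(P,f')=0$ and
\[
\int|\Res(P,P')|^{-1}\,d\sigma'_{f'}(P')=\partial O(P,f')+O(P,\fcorr).
\]
\end{theorem}

The essential point is that $\fcorr$ does not depend on $P$.

The method comes from the work of Kivinen and Tsai on Shalika germs \cite{KT}. They collect the parahoric orbital integrals of $w\in\mathfrak{gl}_n(F)$ into one symmetric function $\ff_w$. The complete symmetric functions $h_\alpha$ stand for parahoric test functions, and other distributions are reached by a change of basis. We show that integrals of inverse resultants are pairings of $\ff_w$ with power sums (Proposition \ref{prop:powersum}). The proof is Newton's identity, read as a M\"obius inversion on lattices, and in that form it makes sense at any level. We attach to $f'$ a finite family of test functions indexed by the submodules of $(\cO/\varpi^c)^n$. They play the role of the $h_\alpha$, and $\fcorr$ is built from the corresponding power sum. We do not need the elliptic Hall algebra formula for $\ff_w$.

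Two other borrowed ideas enter. Averaging the size of a cokernel by counting surjections is the moment method for random $p$-adic matrices \cite{FW,Wood}. Applying Tate's functional equation to zeta functions of lattices goes back to Bushnell and Reiner \cite{BR}, and was used for orbital integrals by Yun \cite{Yun}.

\begin{remark}
Our results have three limits. We treat the basic isogeny class, which is the Lubin--Tate tower, and not the non-basic classes of \cite{LM1}. Outside Corollary \ref{cor:main}, the existence of a transfer is a hypothesis. Finally, we do not show that the correction term vanishes for spherical functions, so the linear arithmetic fundamental lemma is not a consequence.
\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:orb} fixes coordinates, orbital integrals and the notion of transfer. Section \ref{sec:sym} relates resultants to power sums and proves two lemmas on lattice sums. Section \ref{sec:comp} proves Theorem \ref{thm:analytic}. Section \ref{sec:ex} works out two examples, and Section \ref{sec:app} deduces the results on intersection numbers.

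\section{Orbital integrals and transfer}\label{sec:orb}

For lattices in one $F$-vector space, put $[\Lambda:\Lambda']=\log_q(\vol\Lambda/\vol\Lambda')$. The symbol $\EE$ denotes the average over a compact group.

\subsection{Invariants}
Let $K\subset K_1\otimes_FK_2$ be the quadratic \'etale algebra fixed by the product of the two conjugations. Write $\cO_K=\cO\oplus\cO x$, and let $\bar x$ be the conjugate of $x$. Let $\eta$ be the character of $K^\times$ attached to $K_1\otimes K_2/K$. It is trivial on $F^\times$.

Howard and Li \cite[\S2]{HL} attach a monic polynomial $\Inv\in K[T]$ of degree $n$ to any pair of embeddings of $(K_1,K_2)$, or of $(F\times F,K)$, into a central simple algebra of dimension $4n^2$. By their functional equation,
\[
P(T)=(x-\bar x)^n\Inv\Bigl(\frac{T-\bar x}{x-\bar x}\Bigr)
\]
lies in $F[T]$. We call $P$ the invariant of the pair. The substitution changes resultants by a constant, which we absorb in $c_m$. The pair is regular semisimple if $P$ is separable and prime to $(T-x)(T-\bar x)$, and we use the same term for $P$.

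\begin{lemma}\label{lem:beta}
Let $\beta$ be a regular semisimple pair in $D$. Then $P_\beta$ is irreducible, and $P_\beta\ne P^\Psi_g$ for all $g\in G$. There is a nonzero $\lambda\in\cO$, independent of $\beta$, such that $\lambda w$ is integral for every root $w$ of $P_\beta$.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.5.6]{HL}, a regular semisimple pair with invariant $P$ generates a quaternion algebra over $F[T]/(P)$ which depends only on $P$. For $P_\beta$ this algebra lies in $D$, so it is a division algebra of dimension $4n$. Its center is therefore a field, and it cannot act on $F^{2n}$.

Let $x_i$ generate $\cO_{K_i}$. Up to a fixed affine substitution, the roots of $P_\beta$ are the eigenvalues of $\beta_1(x_1)\beta_2(x_2)+\beta_2(\bar x_2)\beta_1(\bar x_1)$ \cite[\S2.4]{HL}. This element lies in the maximal order of $D$.
\end{proof}

\subsection{Coordinates on $G'$}
For an $\cO$-module $A$, put $A_K=A\otimes_\cO\cO_K$ and define $\pr:A_K\to A$ by $\pr(a+bx)=b$. Let $\cV=\Mat_n(K)^2$ and $\cV(\cO)=\Mat_n(\cO_K)^2$. We identify $g=(g_+,g_-)\in\cV$ with the $F$-linear map
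\[
(\pr\circ g_+,\ \pr\circ g_-):K^n\longrightarrow F^n\oplus F^n .
\]
This identifies $\cV$ with $\Mat_{2n}(F)$ and $\cV(\cO)$ with $\Mat_{2n}(\cO)$. Let $G'\subset\cV$ be the set of invertible maps. Let $dg$ be the additive Haar measure giving $\cV(\cO)$ volume $1$, and put $d^\times g=|\det g|^{-2n}dg$. The group $H=GL_n(F)^2\times GL_n(K)$ acts by
\[
g\longmapsto(h_+^{-1}g_+h,\ h_-^{-1}g_-h).
\]

An element $g\in G'$ gives actions of $K$ and of $F\times F$ on $F^n\oplus F^n$. Let $w_+(g)$ be the upper left block of $gxg^{-1}$, and $w_-(g)$ the lower right block of $g\bar xg^{-1}$. The invariant $P_g$ of this pair is the characteristic polynomial of $w_+(g)$ \cite[\S2.4]{HL}. For $Z\in\Mat_n(F)$ and $g=(1,Z-x)$, one has
\[
g^{-1}(a,0)=(Z-\bar x)a,\qquad g^{-1}(0,a)=-a,\qquad w_\pm(g)=Z .
\]

\begin{lemma}\label{lem:det}
For $g\in G'$, the map on row vectors
\[
F[T]^n\oplus F[T]^n\to K[T]^n,\qquad (u_+,u_-)\mapsto u_-g_--(T-x)u_+g_+
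\]
has determinant $\pm\det(g)P_g(T)$. If $P$ is regular semisimple, then $\{g:P_g=P\}$ is a single $H$-orbit.
\end{lemma}

\begin{proof}
Suppose $g_+$ is invertible and write $g_-g_+^{-1}=Z_1-Z_2x$. Then $Z_2$ is invertible because $g$ is, so $g$ lies in the orbit of some $(1,Z-x)$. For that element the map is $(u_-Z-Tu_+)+(u_+-u_-)x$, with determinant $\pm\det(T-Z)$. Both sides of the formula transform under $H$ by the same character, so it holds for all $g$ by density.

Now extend scalars to split $K$, and set $T=x$ or $T=\bar x$. The matrix becomes block triangular, with a multiple of one component of $g_+$ as a diagonal block. Hence $g_+$ is invertible when $P_g$ is regular semisimple. In that case $P_g$ determines $Z$ up to conjugacy.
\end{proof}

\subsection{Orbital integrals}
Fix a nonzero $\lambda\in\cO$. For regular semisimple $P$, let $L=F[T]/(P)$, let $w$ be the class of $T$, and put $\theta=\lambda(w-x)\in L_K$. Let $\cB$ be the set of triples $\gamma=(\gamma_+,\gamma_-,\gamma_3)$, where $\gamma_\pm:F^n\to L$ are $F$-linear isomorphisms and $\gamma_3:K^n\to L_K$ is a $K$-linear isomorphism. Put
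\[
g(\gamma)=(\gamma_+^{-1}\gamma_3,\ \gamma_-^{-1}\theta\gamma_3).
\]
Then $w_\pm(g(\gamma))=\gamma_\pm^{-1}w\gamma_\pm$. By Lemma \ref{lem:det}, the map $\gamma\mapsto g(\gamma)$ identifies $L^\times\backslash\cB$ with the closed set $\{g:P_g=P\}$.

The set $\cB$ is an $H$-torsor. We give it the Haar measure which, on $GL_n(\cO)^2\times GL_n(\cO_K)$, is the restriction of the additive probability measure on integral matrices. For irreducible $P$ we normalize $d^\times a$ on $L^\times$ by $\vol(L^\times/\varpi^\Z)=n$. For an $L^\times$-invariant function $\phi$ on $\cB$, write
\[
\cI[\phi]=\int_{L^\times\backslash\cB}\eta(\det g(\gamma)_+)\,\phi(\gamma)\,d\gamma .
\]
Functions on $G'$ are viewed as functions on $\cB$ through $g(\gamma)$. We define
\[
O(P,f',s)=\cI\bigl[f'\cdot q^{s[\gamma_-\cO^n:\gamma_+\cO^n]}\bigr].
\]
This is the orbital integral of \cite{Guo,HL,LM1}, including a transfer factor, up to the normalization of measures and a factor $q^{ks}$. Changing $\lambda$ also introduces such a factor. It does not affect the derivative when the central value vanishes.

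\begin{definition}\label{def:transfer}
Let $\sigma_f$ be the pushforward of $f(g)\,dg$ under $g\mapsto P^\Psi_g$. Let $\sigma'_{f'}$ be the pushforward of $f'(g)\eta(\det g_+)\,d^\times g$ under $g\mapsto P_g$. We call $f'$ a \emph{transfer} of $f$ if $\sigma'_{f'}=\sigma_f$.
\end{definition}

This is the usual notion. Let $H_i\subset G$ be the centralizer of $\Psi_i(K_i)$. Let $O^\Psi(P,f)$ be the $H_1\times H_2$-orbital integral of $f$ over $\{g:P^\Psi_g=P\}$, taken to be $0$ if this set is empty.

\begin{lemma}\label{lem:weyl}
Use the same measure on the stabilizer $L^\times$ on both sides. There is a constant $C_0>0$ such that $f'$ is a transfer of $f$ if and only if $O(P,f')=C_0\,O^\Psi(P,f)$ for all regular semisimple $P$.
\end{lemma}

\begin{proof}
Both invariant maps are smooth over the regular semisimple locus, whose complement is null. Their nonempty fibers are single orbits with stabilizer $L^\times$ \cite[\S2.5]{HL}. So each measure has a density equal to the orbital integral times a Jacobian. The Jacobian is the absolute value of a ratio of invariant top forms. Over a separable closure of $F$ the two actions become isomorphic, compatibly with the invariants. Hence the two Jacobians are proportional.
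\end{proof}

\section{Symmetric functions and lattice sums}\label{sec:sym}

In this section and the next, $P$ is irreducible and $R=\cO[\lambda w]$ is an order in $L$. Let $\cL$ be the set of $R$-stable lattices in $L$. The set $L^\times\backslash\cL$ is finite. Put $\ord(a)=v(\Nm_{L/F}a)$. The variable $\tau$ is real and tends to $1$ from below.

The M\"obius function of finite modules over a ring is defined by
\[
\sum_{Q'\subset Q}\mu(Q')=\begin{cases}1,&Q=0,\\0,&Q\ne0.\end{cases}
\]
It vanishes on modules that are not semisimple.

\subsection{Resultants and power sums}
This subsection treats the model case of our argument. Assume here that $\lambda=1$.

For a finite $\mathbb F_q[T]$-module $Q$, let $H_Q$ be the symmetric function such that the Hall pairing $\langle H_Q,h_\alpha\rangle$ counts flags of submodules with dimension jumps $\alpha$. It exists because the Hall algebra is commutative \cite[Chapter II]{Mac}. We have
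\[
\langle H_Q,ab\rangle=\sum_{Q'\subset Q}\langle H_{Q'},a\rangle\langle H_{Q/Q'},b\rangle .
\]
Since $\sum_i(-1)^ie_i$ is inverse to $\sum_ih_i$, it follows that $\langle H_Q,(-1)^ie_i\rangle=\mu(Q)$ when $i=\dim Q$. Put
\[
\ff_w=\frac1n\sum_{N\in\cL/\varpi^\Z}H_{N/\varpi N}.
\]
The pairings $\langle\ff_w,h_\alpha\rangle$ are the parahoric orbital integrals of $w$. So $\ff_w$ is the orbital symmetric function of \cite{KT}, in our normalization of $d^\times a$.

\begin{proposition}\label{prop:powersum}
For $r<n$,
\[
\int_{\Mat_r(\cO)}|\det P(Z)|^{-1}dZ=\sum_{d=0}^r\ \langle\ff_w,h_d\,p_{n-d}\rangle\prod_{i=0}^{d-1}(1-q^{i-r}).
\]
\end{proposition}

\begin{proof}
Fix $N\in\cL$. The integrand is the number of $u\in(L/N)^r$ with $uZ=wu$. The entries of such a $u$ span $N'/N$ for some $N'\in\cL$. A given spanning tuple of $N'/N$ satisfies the equation with probability $|N'/N|^{-r}$. The proportion of tuples that span is $\prod_{i<d}(1-q^{i-r})$, where $d=\dim N'/(N+\varpi N')$. It remains to show that, for $d<n$, exactly $\langle\ff_w,h_dp_{n-d}\rangle$ lattices $N'\supset N$ have this value of $d$.

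By M\"obius inversion, the indicator of the condition $N+\varpi N'=N_1$ is the sum of $\mu(N_1/N_2)$ over $N_2\in\cL$ with $N+\varpi N'\subset N_2\subset N_1$. If we weight $N'$ by $\tau^{[N':N]}$ and sum over $N_2$ last, the count becomes
\[
\sum_{N_2\supset N}\tau^{[N_2:N]+d}\Bigl\langle H_{\varpi^{-1}N_2/N_2},\ h_d\sum_i(-\tau)^ie_ih_{n-d-i}\Bigr\rangle .
\]
By Newton's identity, the inner sum is $(1-\tau)p_{n-d}+O((1-\tau)^2)$. Also $(1-\tau)\sum_{N_2\supset N}\tau^{[N_2:N]}H_{\varpi^{-1}N_2/N_2}$ tends to $\ff_w$. Let $\tau\to1$.
\end{proof}

Theorem \ref{thm:analytic} concerns $r=n$, where the resultant has a zero, and test functions of any level. The next two lemmas deal with the zero.

\subsection{Zeta functions of lattices}
For $N\in\cL$ and any $\cO$-lattice $\Lambda\subset L$, define $b_N(\Lambda)$ by
\begin{equation}\label{eq:zeta}
\zeta_N(\Lambda):=\int_{\{a\in L^\times:\,N\subset a\Lambda\}}\tau^{[a\Lambda:N]}\,d^\times a=\frac1{1-\tau}+b_N(\Lambda)+O(1-\tau).
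\end{equation}
The leading coefficient is $1$ by our choice of measure. Let $\Lambda^\circ=\bigcap_{i=0}^{n-1}(\lambda w)^{-i}\Lambda$ be the largest $R$-stable sublattice of $\Lambda$. Since $N\subset a\Lambda$ if and only if $N\subset a\Lambda^\circ$, we have
\begin{equation}\label{eq:b}
b_N(a\Lambda)=b_N(\Lambda),\qquad b_N(\Lambda)=b_N(\Lambda^\circ)-[\Lambda:\Lambda^\circ].
\end{equation}

\begin{lemma}\label{lem:tate}
Let $\Lambda^\vee$ be the trace dual of $\Lambda$, and let $N\Lambda^\vee$ be the product lattice. There is a constant $b_0$, depending only on $L$, such that
\[
\tau^{[\Lambda:N]}\,\EE_{\kappa\in N\Lambda^\vee}\,\tau^{-\ord\kappa}=1+(1-\tau)\bigl(b_N(\Lambda)+b_0\bigr)+O((1-\tau)^2).
\]
\end{lemma}

\begin{proof}
The dual of $N\Lambda^\vee$ is $\{a:aN\subset\Lambda\}$. Apply Tate's local functional equation for $L$ \cite{Tate} to the indicator function of $N\Lambda^\vee$. For $q^{-1}<\tau<1$ it gives
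\[
\Gamma(\tau)\,\EE_{\kappa\in N\Lambda^\vee}\tau^{-\ord\kappa}=\int_{aN\subset\Lambda}\tau^{\ord a}\,d^\times a=\tau^{-[\Lambda:N]}\zeta_N(\Lambda),
\]
where $\Gamma$ is a rational function depending only on $L$. The average tends to $1$, so $\Gamma(\tau)=(1-\tau)^{-1}-b_0+O(1-\tau)$ for some $b_0$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\nu$ be a function on $L^\times\backslash\cL$ with $\sum_\Lambda\nu(\Lambda)=0$. If $\sum_\Lambda\nu(\Lambda)b_N(\Lambda)$ is independent of $N\in\cL$, then $\nu=0$.
\end{lemma}

\begin{proof}
Let $C$ be the common value. Then $\sum_\Lambda\nu(\Lambda)\zeta_N(\Lambda)\to C$ for every $N$. For $N,\Lambda\in\cL$, the definition of $\mu$ gives
\[
\sum_{N'\in\cL,\ N'\supset N}\mu(N'/N)\,\tau^{[N':N]}\,\zeta_{N'}(\Lambda)=\vol\{a\in L^\times:a\Lambda=N\}.
\]
Only submodules $N'/N$ of the socle of $L/N$ contribute. This socle is finite and nonzero, so $\sum_{N'}\mu(N'/N)=0$. Sum the displayed identity against $\nu$ and let $\tau\to1$. The left side tends to $C\sum_{N'}\mu(N'/N)=0$. The right side is a positive multiple of $\nu(N)$.
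\end{proof}

\section{Explicit computation of resultant integrals}\label{sec:comp}

We now prove Theorem \ref{thm:analytic}. Translating $f'$ by a scalar changes neither $\sigma'_{f'}$ nor the orbital integrals, so we assume that $f'$ is supported in $\cV(\cO)$. Put
\[
\Phi(g)=|\lambda|^{n^2}|\det g|^{-n}f'(g),
\]
extended by zero to $\cV$.

\subsection{The correction function}
Nothing in this subsection depends on $P$. Choose $c_0\geq0$ such that $\varpi^{c_0}g^{-1}$ is integral on the support of $f'$. Choose $c_1\geq1$ such that $\Phi$ is invariant under translation by $\varpi^{c_1}\cV(\cO)$ and $\eta$ is trivial on $1+\varpi^{c_1}\cO_K$. Put $c=c_0+c_1$ and
\[
\Omega=\{g\in G'\cap\cV(\cO):\ \lambda\varpi^{c_0}g^{-1}\text{ is integral}\}.
\]
This is a compact open subset of $G'$ containing the support of $f'$.

For a sublattice $M$ of $\cO^n$, or an $\cO_K$-sublattice of $\cO_K^n$, let $\omega(M)$ be the probability that $1+X$ is invertible over $\cO$, respectively $\cO_K$, when the columns of $X$ are uniform in $M$. It is positive and depends only on the image of $M$ modulo $\varpi$. It equals $1$ when that image is zero.

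Let $M$ be a lattice with $\varpi^c\cO^n\subset M\subset\cO^n$. For $g\in\Omega$ put
\[
M_3=\cO_K\cdot\lambda g^{-1}(0\oplus M)+\varpi^{c_1}\cO_K^n,\qquad M_+=\pr(g_+M_3)+\varpi\cO^n .
\]
If $g\in\Omega$ and $M_3\subset\cO_K^n$, define
\begin{equation}\label{eq:E}
E_M(g)=\frac{|\lambda|^{-n^2}|\det g|^n}{\omega(M_+)\,\omega(M)\,\omega(M_3)}\ \EE_{X,Y}\Bigl[\eta(\det(1+X))\,\Phi\bigl(g_+(1+X),\,g_-+Y\bigr)\Bigr].
\end{equation}
Here the columns of $X$ are uniform in $M_3$ and those of $Y$ in $M_K$. Otherwise put $E_M(g)=0$. The lattices $M_3$ and $M_+$ are locally constant in $g$, so $E_M\in C_c^\infty(G')$. For $M=\varpi^c\cO^n$ we have $M_3=\varpi^{c_1}\cO_K^n$, and hence $E_M=f'$.

Let $\widetilde E_M$ be the M\"obius transform of this finite family. It is determined by
\begin{equation}\label{eq:moebius}
E_M=\sum_{M\subset M'\subset\cO^n}\widetilde E_{M'}.\qquad\text{In particular,}\quad\sum_M\widetilde E_M=f'.
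\end{equation}
For $g\in G'$ define lattices in $F^n$ by
\[
J=\{a\in F^n:g^{-1}(a,0)\in\cO_K^n\},
\]
\[
J^\circ=\bigcap_{i=0}^{n-1}(\lambda w_+(g))^{-i}J,\qquad M^\circ=\bigcap_{i=0}^{n-1}(\lambda w_-(g))^{-i}M,
\]
where negative powers denote preimages. These lattices are locally constant in $g$. At $g=g(\gamma)$ we have $\gamma_+J^\circ=(\gamma_+J)^\circ$ and $\gamma_-M^\circ=(\gamma_-M)^\circ$. Finally, put
\begin{equation}\label{eq:corr}
\fcorr=[\cO^n:J^\circ]\,f'-\sum_M[\cO^n:M^\circ]\,\widetilde E_M\ \in C_c^\infty(G').
\end{equation}
The sum is the M\"obius transform weighted by the index. It is the analogue of Newton's identity $p_j=-\sum_i i\,(-1)^ie_ih_{j-i}$.

\subsection{Two regularizations}
For $g\in G'\cap\cV(\cO)$, consider the $L$-linear map
\[
A_g:L^n\oplus L^n\to L_K^n,\qquad u=(u_+,u_-)\mapsto uA_g=u_-g_--\theta u_+g_+ .
\]
It is given by a square matrix of size $2n$ over $R$. Put $\Delta(g)=\Nm_{L/F}\det A_g$ and $r(g)=v(\Res(P,P_g))$. By Lemma \ref{lem:det},
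\begin{equation}\label{eq:Delta}
v(\Delta(g))=r(g)+n\,v(\det g)+n^2v(\lambda).
\end{equation}
Since $P$ is irreducible of degree $n$, we have $\Delta(g)=0$ exactly when $P_g=P$.

Fix $N\in\cL$. If $\Delta(g)\ne0$, the group
\[
S_N(g)=\{u\in(L/N)^{2n}:uA_g=0\}
\]
has $|\Delta(g)|^{-1}$ elements. Let $\ell(u)$ be the length of the $\cO$-module spanned by the entries of $u_+$. Define
\begin{align*}
\Theta_N(f')&=\int\Phi(g)\,\eta(\det g_+)\sum_{u\in S_N(g)}\tau^{\ell(u)}\,dg,\\
\Theta^*(f')&=\int\Phi(g)\,\eta(\det g_+)\,|\Delta(g)|^{-1}\tau^{r(g)}\,dg .
\end{align*}
Both converge absolutely for $\tau<1$ close to $1$, as the next two proofs show. By \eqref{eq:Delta},
\begin{equation}\label{eq:star}
\Theta^*(f')=\int|\Res(P,P')|^{-1}\,\tau^{v(\Res(P,P'))}\,d\sigma'_{f'}(P').
\end{equation}
Thus $\Theta^*$ is the integral we want, while $\Theta_N$ can be unfolded.

\begin{proposition}\label{prop:unfold}
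As $\tau\to1$,
\[
\Theta_N(f')=\frac{O(P,f')}{1-\tau}+\partial O(P,f')+\sum_M\cI\Bigl[\widetilde E_M\cdot\bigl(b_N(\gamma_-M^\circ)-[\cO^n:M^\circ]\bigr)\Bigr]+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: unfolding.} Introduce $u_3=u_+g_+\in(L_K/N_K)^n$. Then $\Theta_N(f')$ is a sum over triples $u=(u_+,u_-,u_3)$. The term of $u$ is $\tau^{\ell(u)}$ times the integral of $\Phi(g)\eta(\det g_+)$ over
\[
C(u)=\{g\in\cV(\cO):\ u_+g_+=u_3,\ \ u_-g_-=\theta u_3\}.
\]
Let $N_\pm/N$ be the $\cO$-span of the entries of $u_\pm$, and $N_3/N_K$ the $\cO_K$-span of the entries of $u_3$. Let $\ell_\pm$ and $\ell_3$ be their lengths over $\cO$. By Nakayama's lemma, $u$ lifts to a triple $\gamma\in\cB$ of bases of $N_+,N_-,N_3$. Put $M'_\pm=\gamma_\pm^{-1}N$ and $M'_3=\gamma_3^{-1}N_K$. The set of all such lifts of $u$ has measure
\[
q^{-n(\ell_++\ell_-+\ell_3)}\,\omega(M'_+)\,\omega(M'_-)\,\omega(M'_3).
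\]

Write $g^0=g(\gamma)$. The set $C(u)$ is empty unless $g^0\in\cV(\cO)$. In that case, since $(M'_+)_K=g^0_+M'_3$, it consists of the elements
\[
\bigl(g^0_+(1+X),\ g^0_-+Y\bigr),
\]
where the columns of $X$ lie in $M'_3$ and those of $Y$ in $(M'_-)_K$. Its volume is $q^{-2n(\ell_++\ell_-)}$.

In the bases $\gamma$, the map $(\pr,\pr\circ\,\theta):N_3\to N_+\oplus N_-$ is $g^0$. It sends $N_K$ to a sublattice of $N\oplus N$ of index $nv(\lambda)$ which contains $\lambda(N\oplus N)$. Hence
\[
\ell_++\ell_--\ell_3=v(\det g^0)-nv(\lambda).
\]
So the volume of $C(u)$, divided by the measure of the set of lifts, is
\[
\frac{|\lambda|^{-n^2}|\det g^0|^n}{\omega(M'_+)\,\omega(M'_-)\,\omega(M'_3)} .
\]
This turns the sum over $u$ into an integral over $\gamma\in\cB$. The domain is defined by $g^0\in\cV(\cO)$, $M'_-\subset\cO^n$ and $M'_3\subset\cO_K^n$. These conditions imply $M'_+\subset\cO^n$.

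\emph{Step 2: the support.} Suppose $C(u)$ contains a point $g$ of the support of $\Phi$. The cokernel of $N_3/N_K\to N_+/N\oplus N_-/N$ is a quotient of the cokernel of $g:\cO_K^n\to\cO^{2n}$. So it is killed by $\varpi^{c_0}$. By Step 1, the cokernel of $g^0$ is then killed by $\lambda\varpi^{c_0}$. Thus only $g^0\in\Omega$ contribute.

\emph{Step 3: the level.} Put $M=M'_-+\varpi^c\cO^n$, and form $M_3$ and $M_+$ at the point $g^0$. We have $\lambda(g^0)^{-1}(0,a)=-\gamma_3^{-1}\gamma_-a$. Since $g^0\in\Omega$, it follows that
\[
M_3=M'_3+\varpi^{c_1}\cO_K^n,\qquad M_+=M'_++\varpi\cO^n .
\]
We claim that replacing $(M'_+,M'_-,M'_3)$ by $(M_+,M,M_3)$ does not change the integrand. This is clear for the domain, for the factors $\omega$, and for the average over $Y$.

For the average over $X$, let $\pi:\cO_K^n\to\cO_K^n/M'_3$ be the projection. The matrix $B=1+X$ runs over $\{B:\pi B=\pi\}$. After the replacement it runs over the disjoint union of the sets $\{B:\pi B=\pi'\}$, where $\pi'\equiv\pi$ modulo $\varpi^{c_1}$. Since $\pi$ is surjective, each $\pi'$ equals $\pi k$ for some $k\in1+\varpi^{c_1}\Mat_n(\cO_K)$. So each of these sets is a right translate of the original one by such a $k$. The function $B\mapsto\eta(\det B)\Phi(g^0_+B,\cdot)$ is invariant under these translations. This proves the claim, and we obtain
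\begin{equation}\label{eq:unfolded}
\Theta_N(f')=\int_{\{\gamma\in\cB:\,N\subset\gamma_-\cO^n\}}\eta(\det g^0_+)\,E_{\gamma_-^{-1}N+\varpi^c\cO^n}(g^0)\,\tau^{[\gamma_+\cO^n:N]}\,d\gamma .
\end{equation}
The image of $\{\gamma:g^0\in\Omega\}$ in $L^\times\backslash\cB$ is compact. Running Steps 1--3 with $|\Phi|$ and trivial $\eta$, and using \eqref{eq:zeta}, shows absolute convergence for $\tau<1$. This justifies the rearrangements.

\emph{Step 4: change of basis.} By \eqref{eq:moebius}, the integrand of \eqref{eq:unfolded}, extended by zero to $\cB$, is
\[
\eta(\det g^0_+)\,\tau^{[\gamma_+\cO^n:N]}\sum_{M:\ N\subset\gamma_-M}\widetilde E_M(g^0).
\]
Integrating first over $L^\times$ gives
\[
\Theta_N(f')=\sum_M\cI\Bigl[\widetilde E_M\cdot\tau^{[\gamma_+\cO^n:\gamma_-\cO^n]+[\cO^n:M]}\,\zeta_N(\gamma_-M)\Bigr].
\]
Each integrand is locally constant with compact support on $L^\times\backslash\cB$. Expand at $\tau=1$, using \eqref{eq:zeta}, \eqref{eq:b} and $\sum_M\widetilde E_M=f'$. The exponent $[\gamma_+\cO^n:\gamma_-\cO^n]$ contributes
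\[
\cI\bigl[f'\cdot[\gamma_-\cO^n:\gamma_+\cO^n]\bigr]=\partial O(P,f'),
\]
and the remaining terms are as stated.
\end{proof}

\begin{proposition}\label{prop:compare}
There is a constant $b_1$, depending only on $P$ and $\lambda$, such that
\[
\lim_{\tau\to1}\bigl(\Theta_N(f')-\Theta^*(f')\bigr)=\cI\Bigl[f'\cdot\bigl(b_N(\gamma_+J^\circ)-[\cO^n:J^\circ]+b_1\bigr)\Bigr].
\]
\end{proposition}

\begin{proof}
Both sides are linear in $f'$. Suppose first that the support of $f'$ misses the orbit $\{P_g=P\}$. Then $\Delta$ is bounded below on it, so $r(g)$ and $\ell(u)$ are bounded, and both sides vanish. We may therefore assume that $f'$ is supported in an arbitrarily small neighborhood $U$ of a point $g^0=g(\gamma)$.

\emph{Step 1: the kernel and cokernel at $g^0$.} Since $P$ is separable, Lemma \ref{lem:det} shows that $A_{g^0}$ has corank one over $L$. Its kernel is spanned by the row vector $\mathbf u=(\gamma_+,\gamma_-)$. So its adjugate is $\mathbf v\mathbf u$ for a unique column vector $\mathbf v$, and $\mathbf v$ annihilates the image of $A_{g^0}$.

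Use $\pr$ to identify the target $L_K^n$ with $\Hom_F(K^n,L)$. An $L$-linear functional $\mathbf v$ on this space corresponds to an $F$-linear map $\iota:L\to K^n$, through $\tr_{L/F}(y\mathbf v)=\tr(y\circ\iota)$. Put $\Lambda=\iota^{-1}(\cO_K^n)$. The entries of $\mathbf v$ span $\Lambda^\vee$, so $y\mapsto y\mathbf v$ maps $N_K^n$ onto $N\Lambda^\vee$.

We compute $\Lambda$. Put $\iota_1(a)=\gamma_3^{-1}((w-\bar x)a)$. For $u_\pm=U_\pm\gamma_\pm$ with $U_\pm\in\End_F(L)$,
\[
(uA_{g^0})\circ\iota_1=\pr\circ(U_-\theta-\theta U_+)(w-\bar x)=\lambda(U_+w-wU_+),
\]
which has trace zero. So the functional attached to $\iota_1$ also annihilates the image, and it is an $L$-multiple of $\mathbf v$. When $\gamma$ is moved by $H$, the vector $\mathbf u$ and the map $\iota_1$ transform naturally. The adjugate acquires in addition the character by which $\det g$ transforms. Hence
\[
\iota(a)=\iota_1(e\det(g^0)\,a)
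\]
with $e\in L^\times$ independent of $\gamma$. Since $g^0\iota_1(a)=(\gamma_+^{-1}a,0)$, we get
\begin{equation}\label{eq:Lambda}
\Lambda=(e\det g^0)^{-1}\gamma_+J .
\end{equation}

\emph{Step 2: nearby $g$.} Apply the Schur complement formula to an invertible minor of size $2n-1$. For $g\in U$ with $\Delta(g)\neq0$ it gives
\[
A_g^{-1}=\frac{\mathbf v_g\mathbf u_g}{\det A_g}+B_g .
\]
Here $\mathbf v_g,\mathbf u_g,B_g$ are continuous on $U$, with $\mathbf v_{g^0}=\mathbf v$ and $\mathbf u_{g^0}=\mathbf u$. Shrink $U$ so that three things are constant on it: the lattice spanned by the entries of $\mathbf v_g$, the lattice spanned by the first $n$ entries of $\mathbf u_g$, and $v(\det g)$.

If $y$ is uniform in $N_K^n$, then $u=yA_g^{-1}$ is uniform in $S_N(g)$, and $\kappa=y\mathbf v_g$ is uniform in $N\Lambda^\vee$. Moreover $u$ differs from $(\kappa/\det A_g)\mathbf u_g$ by a bounded vector. So there is a constant $C$ with the following property. If $\ord\kappa\leq v(\Delta(g))-C$, then the entries of $u_+$ and $N$ together span $(\kappa/\det A_g)\gamma_+\cO^n$, and
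\[
\ell(u)=v(\Delta(g))-\ord\kappa+[\gamma_+\cO^n:N].
\]
The opposite event has probability $O(|\Delta(g)|)$, and $\ell(u)$ is bounded on it. Using \eqref{eq:Delta}, we obtain
\begin{equation}\label{eq:local}
\sum_{u\in S_N(g)}\tau^{\ell(u)}=\Xi\cdot|\Delta(g)|^{-1}\tau^{r(g)}+\varepsilon(g,\tau),
\end{equation}
where
\[
\Xi=\tau^{nv(\det g^0)+n^2v(\lambda)+[\gamma_+\cO^n:N]}\ \EE_{\kappa\in N\Lambda^\vee}\,\tau^{-\ord\kappa}.
\]
The error $\varepsilon$ comes only from the opposite event. That event contributes $O(1)$ to the left side, and $O\bigl(\sum_{j>-C}(q\tau)^{-j}\bigr)$ to the main term. So $\varepsilon$ is bounded uniformly for $\tau$ near $1$. For each $g$ it is continuous in $\tau$ and vanishes at $\tau=1$. Formula \eqref{eq:local} also shows that $\Theta^*(f')$ converges absolutely.

\emph{Step 3: conclusion.} By Lemma \ref{lem:tate}, together with \eqref{eq:Lambda} and \eqref{eq:b}, we have $\Xi=1+(1-\tau)\xi+O((1-\tau)^2)$, where
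\[
\xi=b_N(\gamma_+J^\circ)-[\cO^n:J^\circ]+b_1,\qquad b_1=b_0+\ord e-n^2v(\lambda).
\]
This expression is locally constant on the orbit, so we may assume it is constant on the part of the orbit in $U$. By \eqref{eq:local} and dominated convergence, $\Theta_N(f')=\Xi\,\Theta^*(f')+o(1)$. By Proposition \ref{prop:unfold}, $(1-\tau)\Theta_N(f')\to O(P,f')$. Therefore
\[
\Theta_N(f')-\Theta^*(f')=(1-\Xi^{-1})\,\Theta_N(f')+o(1)\longrightarrow\xi\,O(P,f').\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:analytic}}
The measure $\sigma'_{f'}$ is finite, has compact support, and vanishes near $P$. So $|\Res(P,\cdot)|^{-1}$ is bounded on its support. By \eqref{eq:star}, $\Theta^*(f')$ tends to
\[
\Theta:=\int|\Res(P,P')|^{-1}\,d\sigma'_{f'}(P').
\]
By Proposition \ref{prop:compare}, $\Theta_N(f')$ also has a finite limit. Proposition \ref{prop:unfold} then forces $O(P,f')=0$, so the term with $b_1$ disappears. Comparing the two propositions and using \eqref{eq:corr}, we get
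\begin{equation}\label{eq:final}
\Theta=\partial O(P,f')+O(P,\fcorr)+\cI\Bigl[\sum_M\widetilde E_M\,b_N(\gamma_-M^\circ)-f'\,b_N(\gamma_+J^\circ)\Bigr].
\end{equation}

The lattices $\gamma_-M^\circ$ and $\gamma_+J^\circ$ belong to $\cL$. Grouping them by class, we write the last term as $\sum_\Lambda\nu(\Lambda)b_N(\Lambda)$, for a function $\nu$ on $L^\times\backslash\cL$ which does not depend on $N$. Since $\sum_M\widetilde E_M=f'$, we have $\sum_\Lambda\nu(\Lambda)=0$.

Equation \eqref{eq:final} holds for every $N\in\cL$, and its other terms do not involve $N$. By Lemma \ref{lem:rigid}, $\nu=0$. This proves the theorem. \qed

\section{Examples}\label{sec:ex}

We check the signs and constants for $n=1$. Take $K=F\times F$, $x=(1,0)$, $\eta$ unramified and $\lambda=1$. Write $t=q^{-1}$ and $P=T-w$.

\begin{example}
Let $f'=\one_{GL_2(\cO)}$, and suppose $v(w)=k>0$ is odd. Then
\[
O(P,f',s)=(1-t)^4\sum_{j=0}^k(-q^{-s})^j,\qquad\partial O(P,f')=(1-t)^4\,\frac{k+1}2 .
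\]
The measure $\sigma'_{f'}$ is $(1-t)^3dz$ on the set of $z\in\cO$ with $v(z(z-1))$ even. Direct integration gives
\[
\int|w-z|^{-1}d\sigma'_{f'}=(1-t)^4\,\frac{k+1}2 .
\]
So the correction term should vanish. Indeed, here $c=1$, and \eqref{eq:E} gives $E_\cO=f'/(1+t)$ on the orbit. Thus $\fcorr=E_\cO-f'$ is a multiple of $f'$ on the orbit, and $O(P,\fcorr)=0$.
\end{example}

\begin{example}
Let $z\in\cO$ with $z(z-1)$ a unit, and let $f'$ be the indicator function of $(1,z-x)+\varpi^c\cV(\cO)$. Suppose $v(w-z)=k$ with $0\le k<c$. The resultant integral is $q^{k-4c}$. The support of $f'$ misses the orbit, so the derivative is zero and the correction must supply the whole answer.

Formula \eqref{eq:corr} reads $\fcorr=\sum_{i=0}^{c-1}E_{\varpi^i\cO}-cf'$. We find $O(P,E_\cO)=q^{-4c}$. For $1\le i\le k$ we find $O(P,E_{\varpi^i\cO})=(q^i-q^{i-1})q^{-4c}$, and the other terms vanish. The total is $q^{k-4c}$, as required.
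\end{example}

\section{Applications to the Lubin--Tate tower}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\lambda$ as in Lemma \ref{lem:beta}, and define $\fcorr$ by \eqref{eq:corr}. Let $\beta$ be regular semisimple. The measure $\sigma'_{f'}=\sigma_f$ is supported on the compact set $\{P^\Psi_g:f(g)\neq0\}$. By Lemma \ref{lem:beta}, this set does not contain $P_\beta$. So Theorem \ref{thm:analytic} applies to $P_\beta$, and its left side is $\Int(\beta,f)$. This proves (a).

For (b) we use the standard device for absorbing a correction term (cf.\ \cite{RSZ,LM2}). For $\phi\in C_c^\infty(G')$ put $\phi^\flat(g_+,g_-)=\phi(\varpi^{-1}g_+,g_-)$. Since $\eta$ is trivial on $F^\times$, we have
\[
\sigma'_{\phi^\flat}=\sigma'_\phi,\qquad O(P,\phi^\flat,s)=q^{-ns}\,O(P,\phi,s).
\]
Hence
\[
f''=f'+\frac1n\bigl(\fcorr-(\fcorr)^\flat\bigr)
\]
is again a transfer of $f$, and $\partial O(P,f'')=\partial O(P,f')+O(P,\fcorr)$. Now (b) follows from (a).
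\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We use the main theorem of \cite{ZC}. It states that if $F$ has characteristic zero and $K_1\cong K_2$, then for every $f\in C_c^\infty(G)$ there is $f'\in C_c^\infty(G')$ with the following property. The $\eta$-twisted orbital integrals of $f'$, multiplied by a transfer factor, equal those of $f$ on matching regular semisimple orbits, and they vanish on the other regular semisimple orbits.

On matching orbits, the conventions there differ from ours by a constant and by the quadratic character of $K_1/F$ evaluated at $\det g$. Both can be absorbed in $f'$. By Lemma \ref{lem:weyl}, $f$ therefore has a transfer in the sense of Definition \ref{def:transfer}. The first assertion now follows from Theorem \ref{thm:main}(b), and the second from Theorem \ref{thm:li}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BR} C. J. Bushnell and I. Reiner, \emph{Zeta functions of arithmetic orders and Solomon's conjectures}, Math. Z. 173 (1980).
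\bibitem{FW} E. Friedman and L. C. Washington, \emph{On the distribution of divisor class groups of curves over a finite field}, in Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989.
\bibitem{Gr} B. H. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).
\bibitem{Guo} J. Guo, \emph{On a generalization of a result of Waldspurger}, Canad. J. Math. 48 (1996).
\bibitem{HL} B. Howard and Q. Li, \emph{Intersections in Lubin--Tate space and biquadratic fundamental lemmas}, arXiv:2010.07365.
\bibitem{HM} N. Hultberg and A. Mihatsch, \emph{A linear AFL for quaternion algebras}, arXiv:2308.02458.
\bibitem{KT} O. Kivinen and C.-C. Tsai, \emph{Shalika germs for tamely ramified elements in $GL_n$}, arXiv:2209.02509.
\bibitem{Li1} Q. Li, \emph{An intersection number formula for CM cycles in Lubin--Tate towers}, Duke Math. J. 171 (2022).
\bibitem{Li2} Q. Li, \emph{A computational proof of the linear arithmetic fundamental lemma for $GL_4$}, Canad. J. Math. 74 (2022).
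\bibitem{Li3} Q. Li, \emph{A proof of the biquadratic linear AFL for $GL(4)$}, arXiv:2505.22625.
\bibitem{LM1} Q. Li and A. Mihatsch, \emph{On the linear AFL: the non-basic case}, arXiv:2208.10144.
\bibitem{LM2} Q. Li and A. Mihatsch, \emph{Arithmetic transfer for inner forms of $GL_{2n}$}, arXiv:2307.11716.
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.
\bibitem{Qiu} C. Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, Math. Ann. 384 (2022).
\bibitem{RSZ} M. Rapoport, B. Smithling and W. Zhang, \emph{On the arithmetic transfer conjecture for exotic smooth formal moduli spaces}, Duke Math. J. 166 (2017).
\bibitem{Tate} J. Tate, \emph{Fourier analysis in number fields and Hecke's zeta-functions}, in Algebraic Number Theory (Brighton, 1965), 1967.
\bibitem{Wood} M. M. Wood, \emph{Random integral matrices and the Cohen--Lenstra heuristics}, Amer. J. Math. 141 (2019).
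\bibitem{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies 184, Princeton Univ. Press, 2013.
\bibitem{Yun} Z. Yun, \emph{Orbital integrals and Dedekind zeta functions}, in The legacy of Srinivasa Ramanujan, Ramanujan Math. Soc., 2013.
\bibitem{ZC} C. Zhang, \emph{On the smooth transfer for Guo--Jacquet relative trace formulae}, Compos. Math. 151 (2015); arXiv:1302.1639.
\bibitem{ZW} W. Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. 188 (2012).
\bibitem{ZZ} Z. Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, Duke Math. J. 174 (2025).
\end{thebibliography}

\end{document}
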